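\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Growth of Diophantine sets]{Diophantine sets in hyperbolic groups have polynomial or exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of an arbitrary existentially definable set in a torsion-free hyperbolic group. The number of its points of length at most $n$ is either bounded by a polynomial, or within constant factors of $n^d e^{\delta n/m}$. Here $\delta$ is the growth exponent of the group, and $m\geq 1$ and $d\geq 0$ are integers which can be computed from the defining formula. In particular, the solution set of a system of equations over a free group never has intermediate growth.

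We also obtain the growth exponent for conjugacy classes, and a corresponding dichotomy for word equations with regular constraints.
\end{abstract}

\maketitle

\subsection*{Introduction}
In this paper we count solutions of equations. Let $\Gam$ be a non-elementary torsion-free hyperbolic group, for example a free group of rank at least two. Let $D\subseteq\Gam^k$ be the solution set of a finite system of equations and inequations with constants, or a projection of such a set. We ask whether $D$ can have intermediate growth, which exponential rates occur, and whether the rate can be computed.

We answer all three questions. Add a free generator $t$ to $\Gam$, and let $m$ be the least positive number of occurrences of $t^{\pm1}$ in a point of $D$ over $\Gam*\langle t\rangle$. If no point involves $t$, the growth of $D$ is polynomially bounded. Otherwise it has order $n^de^{\delta n/m}$, and the integer $d$ is read off in a similar way after adding several free generators.

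Sharp counts were known for particular equations. Parkkonen and Paulin \cite{PP} count the elements of one conjugacy class. Park \cite{Park} counts conjugacy classes of commutators in free groups, and Erlandsson and Souto \cite{ES} count geodesics of given commutator length on hyperbolic surfaces. These results are more precise than ours in the cases they cover, but rely on the shape of the equation. For general formulas, Kharlampovich and Myasnikov \cite{KM} show that a definable subset of a free group is negligible or co-negligible in the sense of Bestvina and Feighn. This does not determine the growth of a negligible set. Evetts and Levine \cite{EL} treat arbitrary systems over virtually abelian groups. Over hyperbolic groups, solution sets are EDT0L languages \cite{CE}, but such languages can have intermediate growth \cite{GM,CEF}. To our knowledge the three questions were open for general systems, even over free groups.

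The idea that a growth rate should be governed by the least number of occurrences of a free generator appears in the discussion of automorphic orbits by Puder and Wu \cite{PW}. Our main combinatorial tool is the transport of interval pairings, which goes back to Makanin \cite{Mak} and which we use as in Agol, Hass and Thurston \cite{AHT}. It eliminates the quantified unknowns, however long their values are, without increasing the size of the description.

The growth theorem holds for a class of $\exists\forall$-formulas containing the existential ones. We do not prove it for all first-order formulas, we do not treat groups with torsion, and we do not determine the degree in the polynomial case.

\subsection*{Article organisation}
Section~\ref{sec:prelim} fixes notation and states the results we quote. The main theorems are in Section~\ref{sec:main}. Section~\ref{sec:monoid} develops the combinatorics of pairings and proves the monoid case. Section~\ref{sec:group} proves the group case. There we first obtain an upper bound with a polynomial loss, then the lower bound, and finally remove the loss. Section~\ref{sec:ex} gives examples.

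\section{Preliminaries}\label{sec:prelim}

We write $f\asymp g$ if $f(n)/g(n)$ lies between two positive constants for all large $n$. The length of a tuple is the sum of the lengths of its entries.

\subsection{Hyperbolic groups}
Throughout, $\Gam$ is a non-elementary torsion-free hyperbolic group acting properly and cocompactly by isometries on a proper geodesic space $X$, such as a Cayley graph. We fix $o\in X$, identify $g$ with $go$, and put $|g|=d(o,go)$. We use the following standard facts; see \cite{Coo} for the first and \cite{BH,Gro} for the others.

\begin{itemize}
\item[(H1)] There is $\delta>0$ with $\#\{g\in\Gam:|g|\leq n\}\asymp e^{\delta n}$. Hence $\Gam^r$ has $O((n+1)^{r-1}e^{\delta n})$ points of length at most $n$, for $r\geq1$.
\item[(H2)] A quasigeodesic stays boundedly close to a geodesic with the same endpoints, and its projection to that geodesic is monotone up to a bounded error. Consequently, if disjoint subpaths of a quasigeodesic from $1$ to $y$ are labelled $z_1,\dots,z_j$, then $\sum_i(|z_i|-C)\leq|y|$. The constant $C$ depends only on $X$ and the quasigeodesic constants.
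\item[(H3)] A broken geodesic with bounded Gromov products at its corners and sufficiently long sides is a quasigeodesic, with uniform constants.
\item[(H4)] Every nontrivial element is loxodromic and has cyclic centralizer. Translation lengths are bounded away from zero, so a coset of such a centralizer has $O(n)$ elements of length at most $n$, uniformly. Pairs of fixed points of loxodromic elements are dense in $\partial X\times\partial X$.
\end{itemize}

Put $\Gam_r=\Gam*F(t_1,\dots,t_r)$. We call the $t_i$ \emph{letters} and the $t_i^{\pm1}$ \emph{symbols}. Every element of $\Gam_r$ has a unique normal form
\[
\gam_0a_1\gam_1\cdots a_\mu\gam_\mu ,
\]
where the $a_i$ are symbols, the \emph{coefficients} $\gam_i$ lie in $\Gam$, and $\gam_i\neq1$ whenever $a_{i+1}=a_i^{-1}$. The \emph{multiplicity} of $t_i$ in a tuple $w$ is the number of occurrences of $t_i^{\pm1}$ in its normal forms. For $g\in\Gam^r$ we write $w(g)$ for the image of $w$ under $t_i\mapsto g_i$.

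\subsection{Formulas}
A formula $\Phi(y)$ is \emph{special} if it is a finite disjunction of formulas
\begin{equation}\label{eq:special}
\exists x\,\bigl(U(y,x)\wedge\neg\exists z\,V(y,x,z)\bigr).
\end{equation}
Here $x,y,z$ are tuples, $U$ is a finite system of equations, and $V$ is a finite disjunction of such systems. Constants are allowed. A tuple $x$ satisfying the bracket is a \emph{witness} for $y$. Every existential formula is equivalent to a special one in which $z$ is empty.

\begin{lemma}\label{lem:lift}
Let $\rho:H\to G$ be a retraction onto a subgroup containing the constants. If $U(y,x)$ holds in $H$ and $\rho(x)$ is a witness for $\rho(y)$ in $G$, then $x$ is a witness for $y$ in $H$.
\end{lemma}
\begin{proof}
If $V(y,x,z)$ held in $H$, then $V(\rho(y),\rho(x),\rho(z))$ would hold in $G$.
\end{proof}

We also use that automorphisms fixing the constants preserve every formula.

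\subsection{Quoted results}
The first result provides canonical representatives. It is due to Rips and Sela \cite[Theorem~4.2]{RS}; see also \cite[Section~3]{Dah}.

\begin{theorem}\label{thm:RS}
Let $G$ be a torsion-free hyperbolic group with finite generating set $A$. Fix finitely many equations $x_1x_2x_3=1$, where each $x_i$ is an unknown or its inverse. There is $\kappa$ with the following property. For every solution, the values of the unknowns are represented by freely reduced $(\kappa,\kappa)$-quasigeodesic words $\theta(x)$, with $\theta(x^{-1})=\theta(x)^{-1}$, such that for each equation
\[
\theta(x_i)=l_ic_il_{i+1}^{-1}\quad\text{in }F(A)\qquad(i\bmod 3)
\]
for some words $l_i,c_i$ with $|c_i|\leq\kappa$ and $c_1c_2c_3=1$ in $G$.
\end{theorem}

The second result is needed only for computability.

\begin{theorem}\label{thm:dec}
The following problems are decidable.
\begin{enumerate}
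\item Solvability of word equations with regular constraints in a free monoid \textup{\cite{Mak,Sch}}.
\item Solvability of equations and inequations in a hyperbolic group, where unknowns may be constrained to lie in the images of given regular languages of geodesic words \textup{\cite{DG}}.
\end{enumerate}
\end{theorem}

\section{Growth of solution sets: the main results}\label{sec:main}

Let $\Phi$ be a special formula with constants in $\Gam$ and $k$ free variables. Put
\[
N_\Phi(n)=\#\{y\in\Gam^k:\ \Gam\models\Phi(y),\ |y|\leq n\}.
\]
Let $m=m(\Phi)$ be the least positive multiplicity of $t_1$ in a tuple satisfying $\Phi$ in $\Gam_1$. If no such tuple involves $t_1$, put $m=\infty$.

\begin{definition}\label{def:template}
A \emph{template} of rank $r$ and multiplicity $\mu$ is a tuple $w\in\Gam_r^k$ which satisfies $\Phi$ in $\Gam_r$, and in which each of $t_1,\dots,t_r$ has multiplicity $\mu$.

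Read the entries of $w$ in both directions, that is, consider them together with their inverses. Then each symbol $a$ occurs exactly $\mu$ times. An occurrence is either the last symbol of its word, or is followed by a coefficient $\gam$ and a symbol $b$. In the latter case $(\gam,b)$ is its \emph{continuation}. The template is \emph{redundant} if, for some symbol, all $\mu$ occurrences have a continuation and these continuations are equal.
\end{definition}

If $m<\infty$, define $d=d(\Phi)$ by letting $d+1$ be the supremum of the ranks of irredundant templates of multiplicity $m$. Neither $m$ nor $d$ depends on $X$.

\begin{theorem}\label{thm:main}
Let $\Phi$ be a special formula with constants in $\Gam$.
\begin{enumerate}
\item If $m=\infty$, then $N_\Phi$ is bounded by a polynomial.
\item If $m<\infty$, then $d$ is a nonnegative integer and
\[
N_\Phi(n)\asymp n^d\,e^{\delta n/m}.
\]
\item If $\Phi$ is existential, then $m$ is computable, and so is $d$ when $m<\infty$.
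\end{enumerate}
\end{theorem}

Thus in the free group of rank $q\geq2$, with its standard generators, the only growth rates are $1$ and the roots $(2q-1)^{1/m}$.

For $k=1$ we can also count conjugacy classes. Let $N^\circ_\Phi(n)$ be the number of classes which contain an element satisfying $\Phi$ and an element of length at most $n$. Let $m^\circ$ be the least positive multiplicity of $t_1$ in the cyclic reduction of an element satisfying $\Phi$ in $\Gam_1$, or $\infty$ if there is none.

\begin{theorem}\label{thm:conj}
If $m^\circ=\infty$, then $N^\circ_\Phi$ is bounded by a polynomial. Otherwise there are $c,C>0$ such that, for large $n$,
\[
c\,n^{-1}e^{\delta n/m^\circ}\leq N^\circ_\Phi(n)\leq n^Ce^{\delta n/m^\circ}.
\]
If $\Phi$ is existential, then $m^\circ$ is computable.
\end{theorem}

For instance, this gives the growth exponent of the closed geodesics in a closed negatively curved manifold which represent values of a given group word.

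For the monoid case, fix a finite alphabet $A$ and a homomorphism $h:A^*\to M$ onto a finite monoid. We consider finite systems of word equations over $A$ with constraints $h(x)\in R_x\subseteq M$.

\begin{theorem}\label{thm:monoid}
Given such a solvable system and a tuple $y$ of its unknowns, let $N(n)$ count the values of $y$ of length at most $n$ over all solutions. One can compute a real algebraic number $\beta\geq1$ such that, for some $c,C>0$ and all large $n$,
\[
c\,\beta^n\leq N(n)\leq n^C\beta^n .
\]
\end{theorem}

\section{The monoid case: proof of Theorem~\ref{thm:monoid}}\label{sec:monoid}

\subsection{Texts and pairings}
The lemmas of this subsection serve both monoids and groups. A \emph{text} is a finite sequence of words written one after another, and its positions are called \emph{cells}. In the group case the words are freely reduced.

A \emph{pairing} is an isometry between two intervals of cells, each contained in one word. It is either a translation between equal factors or, in the group case, a reflection between mutually inverse factors. The two intervals of a reflection are disjoint, because no nonempty reduced word equals its inverse.

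A set of pairings generates an equivalence relation on cells. It also determines a sign for each pair of equivalent cells, which says whether they carry equal or inverse letters.

\begin{lemma}\label{lem:elim}
Suppose the relation is generated by $q$ pairings. Then its restriction to any initial segment of the text is generated by at most $q$ pairings of that segment.
\end{lemma}
\begin{proof}
It suffices to remove the last cell $c$. Discard identity pairings. Each remaining pairing has at most one interval containing $c$. If no interval contains $c$, we are done.

Otherwise choose a pairing $f:I\to I'$ with $c\in I$ and $I$ as long as possible. Every other pairing $g:J\to J'$ with $c\in J$ satisfies $J\subseteq I$. Replace it by $gf^{-1}:f(J)\to J'$. This does not change the relation, since we keep $f$. As $c\notin I'$, the only link involving $c$ is now the one between $c$ and $f(c)$. Delete that link from $f$.
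\end{proof}

The next lemma is a form of the familiar principle that every essential factor of a solution has an occurrence at a cut; compare \cite{PR}.

\begin{lemma}\label{lem:blocks}
A text with $p$ words and $q$ pairings can be divided into intervals, called \emph{blocks}, with the following properties. Each word and each interval of a pairing is a union of blocks. Pairings map blocks onto blocks. The blocks form at most $2(4q+p+1)$ classes under the pairings.
\end{lemma}
\begin{proof}
Call the endpoints of the words and of the intervals of the pairings \emph{initial cuts}. Close this set under the pairings and their inverses, and cut the text at all resulting points. The first two properties follow.

Given a block, take a shortest sequence of pairings carrying one of its endpoints to an initial cut. Until it arrives, the point is interior to the interval of the next pairing, so the block is carried along with it. Hence each class contains a block adjacent to an initial cut.
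\end{proof}

Each class has a word $v$ such that all its blocks read $v$ or $v^{-1}$. Replacing these blocks by $v'$ and $v'^{-1}$, for any word $v'$, preserves the equalities expressed by the pairings. The \emph{pattern} of the first $k$ words is their expression in terms of the classes and their inverses, up to renaming and inverting classes.

\begin{lemma}\label{lem:patterns}
Fix $p$ and $q$. Among all texts with at most $p$ words and $q$ pairings whose first $k$ words have total length at most $n$, these words have at most $(n+2)^C$ different patterns, where $C=C(p,q)$.
\end{lemma}
\begin{proof}
Record the lengths of the first $k$ words and the pairings which Lemma~\ref{lem:elim} provides on them. For each class meeting these words, record the position of one of its blocks there. This is a bounded list of integers of size $O(n+1)$. The cells equivalent to the first cell of a recorded block, with their signs, locate and orient all blocks of that class in the first $k$ words. So the list determines the pattern.
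\end{proof}

Note that the remaining words may be arbitrarily long.

\subsection{Proof of Theorem~\ref{thm:monoid}}
For $e\in M$, let $\beta_e\geq1$ be the exponential growth rate of the regular language $h^{-1}(e)$. It is either $1$ or the spectral radius of a trim deterministic automaton for that language. The language has at most $(\ell+2)^{O(1)}\beta_e^\ell$ words of length $\ell$. For large $\ell$ it has at least $c\beta_e^\ell$ words of some common length at most $\ell$.

Add a letter $t$ to $A$, with $h(t)=e$. Let $m_e$ be the least positive number of occurrences of $t$ in the value of $y$ in a solution, or $\infty$. It is computable by Theorem~\ref{thm:dec}(1): first decide whether it is finite, then test $1,2,\dots$ in turn. Put
\[
\beta=\max_{e\in M}\beta_e^{1/m_e}.
\]

For the lower bound we may assume $\beta>1$. Take $e$ attaining the maximum and a solution attaining $m_e$. Substitute for $t$ the words of $h^{-1}(e)$ of one length. Different words give different values of $y$, so $N(n)\geq c\beta^n$.

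For the upper bound, form a text from a solution. It consists of the values of $y$, then the other values, then one cell for each letter of $A$. The equations are expressed by boundedly many pairings, one for each overlap between a symbol on a left-hand side and a symbol on the corresponding right-hand side.

Consider a class meeting $y$, with word $v$. If it contains a cell of a constant, then $|v|=1$. Otherwise we can replace its blocks by a new letter with image $h(v)$, so the class occurs at least $m_{h(v)}$ times in $y$. Fix the pattern and the lengths and $h$-images of these words $v$. By Lemma~\ref{lem:patterns} there are polynomially many choices. Up to a polynomial factor, the number of choices for the words themselves is at most
\[
\prod_v\beta_{h(v)}^{|v|}\leq\beta^{\sum_v m_{h(v)}|v|}\leq\beta^n .
\]
This proves Theorem~\ref{thm:monoid}.

\section{The group case: proofs of Theorems~\ref{thm:main} and~\ref{thm:conj}}\label{sec:group}

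\subsection{Decomposing a solution}
We allow constants in $\Gam_r$ in the next proposition, since we will later apply it to the coefficients of a template.

\begin{proposition}\label{prop:dec}
Let $\Psi(y)$ be a special formula with constants in $G=\Gam_r$, where $r\geq0$. There is $C$ such that every tuple $y$ over $\Gam$ with $G\models\Psi(y)$ can be written as
\[
y=w(z_1,\dots,z_s),\qquad s\leq C,\quad z_j\in\Gam,
\]
where $w$ is a tuple over $\Gam*F(T_1,\dots,T_s)$, each $T_j$ has multiplicity $\mu_j\geq1$ in $w$, and the following hold.
\begin{enumerate}
\item Keep any subset of the $T_j$ and replace each of the others by $z_j$. The resulting tuple satisfies $\Psi$ in the free product of $G$ with the free group on the letters kept.
\item At most $(n+2)^C$ tuples $w$ occur for $|y|\leq n$.
\item For each entry $y_i$, the occurrences of the $z_j^{\pm1}$ given by the normal form of $w_i$ label successive disjoint subpaths of a $(C,C)$-quasigeodesic from $1$ to $y_i$ in $X$.
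\end{enumerate}
\end{proposition}
\begin{proof}
The group $G$ is torsion-free hyperbolic. Let $A$ consist of generators of $\Gam$ and $t_1,\dots,t_r$. Choose a disjunct \eqref{eq:special} of $\Psi$ and a witness for $y$. With auxiliary unknowns we may assume that each equation of $U$ has length three. Apply Theorem~\ref{thm:RS}, treating constants as unknowns.

Form a text from the words $\theta(y_i)$, followed by the other $\theta(x)$ and the reduced forms of all $l_i$ and $c_i$. Each equality of Theorem~\ref{thm:RS} says that a product of four reduced words cancels completely. The letters cancelled between two given factors form an interval in each of them. So these equalities are expressed by boundedly many pairings. Apply Lemma~\ref{lem:blocks}.

Let $K$ bound the length of a closed subpath of a $(\kappa,\kappa)$-quasigeodesic. Consider the path $\theta(y_i)$ in the Cayley graph of $G$. Its ends lie in $\Gam$, and every other coset $g\Gam$ is separated from $\Gam$ by an edge with an endpoint in $\Gam$. Hence all visits to such a coset lie on one closed subpath based in $\Gam$. This has two consequences.
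\begin{itemize}
\item[(a)] Among any $K+1$ consecutive vertices of the path, one lies in $\Gam$.
\item[(b)] If a subword of length greater than $K$ represents an element of $\Gam$, then both its endpoints lie in $\Gam$.
\end{itemize}

Call a class \emph{long} if it meets some $\theta(y_i)$ and its word is longer than $6K+3$, than all the $c_i$, and than the representatives of the constants. This threshold is bounded independently of $y$. Number the long classes $1,\dots,s$. By (a), the word of class $j$ factors as $u_jv_ju_j'$, where
\[
K<|u_j|,|u_j'|\leq2K+1,\qquad |v_j|>K,
\]
and $v_j$ represents some $z_j\in\Gam$.

Obtain $w$ from the $\theta(y_i)$ by writing $u_jT_ju_j'$ for the word of class $j$. By (b), its coefficients lie in $\Gam$. A coefficient between two symbols is represented by a subpath longer than $K$, so it is nontrivial. Thus $w$ is in normal form. Projecting the paths by the retraction $G\to\Gam$ gives (3).

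The tuple $w$ is determined by the pattern, the words $u_j,u_j'$, and the words of the other classes meeting the $\theta(y_i)$. These words are bounded in number and length. So (2) follows from Lemma~\ref{lem:patterns}.

For (1), replace $u_jv_ju_j'$ by $u_jv_jT_ju_j'$ throughout the text, for each $j$ that is kept. The equalities $\theta(x_i)=l_ic_il_{i+1}^{-1}$ persist, and the $c_i$ and the constants are unchanged. Each product $x_1x_2x_3$ is therefore still conjugate to $c_1c_2c_3=1$. We obtain a solution of $U$ in the free product which retracts to the original one under $T_j\mapsto1$. Apply Lemma~\ref{lem:lift}, followed by the automorphism $T_j\mapsto z_j^{-1}T_j$.
\end{proof}

We fix one such decomposition for each $y$.

\begin{corollary}\label{cor:count}
Fix $C_1\geq0$ and $\mu\in\{1,2,\dots,\infty\}$. Consider the tuples $y$ in Proposition~\ref{prop:dec} for which $|z_j|>C_1$ implies $\mu_j\geq\mu$. At most $(n+2)^{O(1)}e^{\delta n/\mu}$ of them have length at most $n$.
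\end{corollary}
\begin{proof}
By (3) and (H2) we have $\sum_j|z_j|\leq n/\mu+O(1)$. Now use (2) and (H1).
\end{proof}

\subsection{Generic substitutions}
Call $E\subseteq\Gam^r$ \emph{thin} if it is defined by a positive existential formula $\Psi$, with constants in $\Gam$, such that $\Psi(t_1,\dots,t_r)$ fails in $\Gam_r$. A finite union of thin sets is thin. A property holds for \emph{generic} $g$ if it holds outside a thin set.

\begin{lemma}\label{lem:thin}
Let $E\subseteq\Gam^r$ be thin, with $r\geq1$, and let $0<\eta<1$. The number of $g\in E$ with $|g|\leq n$ and all $|g_i|\geq\eta n$ is at most $(n+2)^{O(1)}e^{\delta(1-\eta/2)n}$. In particular $E\neq\Gam^r$.
\end{lemma}
\begin{proof}
Decompose $g=w(z_1,\dots,z_s)$ by Proposition~\ref{prop:dec}, with $G=\Gam$. Suppose every entry of $w$ contains a letter $T_j$ with $\mu_j=1$. Then some homomorphism to $\Gam_r$ fixes $\Gam$ and sends $w$ to $(t_1,\dots,t_r)$. This is impossible, because homomorphisms preserve positive existential formulas.

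So some entry $w_i$ contains only letters with $\mu_j\geq2$. Let $\mu_{ij}$ be the multiplicity of $T_j$ in $w_i$. Then $\mu_j-\mu_{ij}/2\geq1$ for all $j$. Put $\ell_j=\max(|z_j|-C,0)$, with $C$ as in (H2). Applying (H2) to each entry gives
\[
\sum_j\ell_j\leq\sum_j(\mu_j-\mu_{ij})\ell_j+\frac12\sum_j\mu_{ij}\ell_j
\leq|g|-\frac{|g_i|}2\leq\Bigl(1-\frac\eta2\Bigr)n .
\]
The bound follows as in Corollary~\ref{cor:count}. For the last statement, take $\eta=1/(2r)$ and compare with (H1).
\end{proof}

\begin{lemma}\label{lem:generic}
Suppose $w$ satisfies $\Phi$ in $\Gam_r$, and let $I\subseteq\{1,\dots,r\}$. Let $w_I$ result from substituting $t_i\mapsto g_i$ for $i\notin I$. For generic $g\in\Gam^r$ the following hold.
\begin{enumerate}
\item The tuple $w_I$ satisfies $\Phi$ in $\Gam*F(t_i:i\in I)$.
\item Each $t_i$ with $i\in I$ has the same multiplicity in $w_I$ as in $w$.
\item If $w$ is an irredundant template, then so is $w_I$.
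\end{enumerate}
\end{lemma}
\begin{proof}
Let $x$ be a witness for $w$. The set of $g$ satisfying $\exists z\,V(w(g),x(g),z)$ is thin. Outside it, $x(g)$ is a witness for $w(g)$. Substitute $t_i\mapsto g_it_i$ for $i\in I$, and $t_i\mapsto g_i$ otherwise. Lemma~\ref{lem:lift} and the automorphism $t_i\mapsto g_i^{-1}t_i$ give (1).

Now write $w$ in normal form with respect to the letters indexed by $I$, with coefficients in $\Gam*F(t_i:i\notin I)$. Two distinct elements of this group have distinct images for generic $g$. Apply this to the coefficients, their inverses and $1$. No cancellation arises, which gives (2). Occurrences with different continuations in $w$ do not acquire equal continuations in $w_I$, and last symbols remain last. This gives (3).
\end{proof}

Taking $I$ to be a singleton, we see:
\begin{equation}\label{eq:atleast}
\text{if $w$ satisfies $\Phi$ in some $\Gam_r$, each letter in $w$ has multiplicity at least $m$.}
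\end{equation}
Corollary~\ref{cor:count} now gives
\begin{equation}\label{eq:rough}
N_\Phi(n)\leq(n+2)^{O(1)}e^{\delta n/m}.
\end{equation}
For $m=\infty$ this is Theorem~\ref{thm:main}(1).

\subsection{Merging letters}\label{subsec:merge}
Suppose all occurrences of a symbol $a$ in a template have continuation $(\gam,b)$. Then $b\neq a$, since the words are finite. Also $b\neq a^{-1}$. Indeed, reading $a\gam a^{-1}$ backwards would give $\gam=\gam^{-1}$, hence $\gam=1$, contrary to the normal form. In particular, templates of rank one are irredundant.

Since $a$ and $b$ occur equally often, every $b$ is preceded by $a\gam$. The automorphism $a\mapsto ab^{-1}\gam^{-1}$ therefore replaces each factor $a\gam b$ by $a$ and removes $b$ from the tuple. The result is in normal form. By Lemma~\ref{lem:generic}(1) it is a template of rank one less. We call this operation \emph{merging}.

\subsection{The lower bound}

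\begin{proposition}\label{prop:lower}
Suppose there is an irredundant template $w$ of rank $r\geq1$ and multiplicity $\mu\geq1$. Then $N_\Phi(n)\geq c\,n^{r-1}e^{\delta n/\mu}$ for some $c>0$ and all large $n$.
\end{proposition}
\begin{proof}
We construct a large set of tuples $g$ on which $g\mapsto w(g)$ has bounded fibres. For a symbol $a=t_i^{\pm1}$ write $g_a=g_i^{\pm1}$.

\smallskip\noindent\textbf{Choosing directions.}
Let $\Omega\subseteq\Gam$ be a finite set containing $1$, the coefficients of $w$ and their inverses. The boundary is infinite, and nontrivial elements fix only two of its points. So we can choose points $\xi_a\in\partial X$ such that the points $\gam\xi_a$ are distinct for distinct pairs $(\gam,a)$ with $\gam\in\Omega$. Choose neighbourhoods $O_a$ of $\xi_a$ in $X\cup\partial X$ such that the sets $\gam O_a$ have disjoint closures. Points in different sets then have bounded Gromov product at $1$. Call $g$ \emph{directed} if $g_a\in O_a$ for every symbol $a$.

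Fix a letter $t$. By (H4) there are two loxodromic elements with attracting points in $O_t$ and distinct repelling points. Let $u_1,u_2$ be high powers of them, and choose $v_1^{-1},v_2^{-1}$ likewise for $O_{t^{-1}}$. Every $h$ is far from the repelling point of some $u_i$, and $h^{-1}$ is far from that of some $v_j^{-1}$. If $h$ is long, then $f=u_ihv_j$ satisfies $f\in O_t$ and $f^{-1}\in O_{t^{-1}}$. Thus such elements $f$ make up a positive proportion of every large ball. By (H1) there is $C_0$ such that at least $c\,e^{\delta\ell}$ of them have length in $(\ell-C_0,\ell]$, for all large $\ell$.

\smallskip\noindent\textbf{Choosing tuples.}
Let $C_w$ be the total length of the coefficients of $w$. Put
\[
n'=(n-C_w)/\mu,\qquad L=n'/r,\qquad \eps=1/(20r\mu).
\]
Consider the directed tuples with $|g|\leq n'$ and $(1-\eps)L\leq|g_i|\leq(1+\eps)L$ for all $i$. There are at least $c\,n^{r-1}e^{\delta n'}$ of them, and they satisfy $|w(g)|\leq n$.

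Discard those for which $\Phi(w(g))$ fails. By Lemmas~\ref{lem:thin} and~\ref{lem:generic} they form an exponentially small proportion. Also discard those for which some $g_i$ satisfies
\begin{equation}\label{eq:conj}
g_i^{-1}ug_i=v\qquad\text{with }u\neq1\text{ and }|u|,|v|\leq L/4 .
\end{equation}
By (H1) and (H4) there are $O(Le^{\delta L/2})$ such elements $g_i$, so this proportion is exponentially small as well. Call the remaining tuples \emph{good}.

\smallskip\noindent\textbf{Bounding the fibres.}
Let $g$ be good and $y=w(g)$. The normal form of $w_i$ defines a broken path from $1$ to $y_i$. We call the endpoints of the sides labelled $g_a$ its \emph{breakpoints}. At a factor $a\gam b$, the two adjacent long sides point into $O_{a^{-1}}$ and $\gam O_b$. These sets are different by the normal form. By (H3) and (H2), each breakpoint lies within $O(1)$ of a geodesic $[1,y_i]$. Its distance from $1$ is the sum of the preceding side lengths, up to $O(1)$.

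Let $g'$ be another good tuple with $w(g')=y$. Corresponding breakpoints are at distance at most $2\eps r\mu L+O(1)\leq L/8$. Suppose an occurrence of $a$ runs from $p$ to $q$ for $g$, and from $ph$ to $qk$ for $g'$. Then $g'_a=h^{-1}g_ak$. If another occurrence of $a$ gave a different pair $(h,k)$, we would obtain a relation \eqref{eq:conj}. Hence $k=k_a$ depends only on $a$, and $g_a'=k_{a^{-1}}^{-1}g_ak_a$. It remains to bound $|k_a|$.

If some occurrence of $a$ is last in its word, then $k_a=1$. So suppose that $|k_a|$ is large, in which case every occurrence has a continuation $(\gam,b)$. The point $qk_a$ is close to the geodesic and within $L/8$ of $q$. Therefore $k_a$ is within $O(1)$ of exactly one of
\[
[1,g_a^{-1}]\quad\text{(backward)},\qquad[1,\gam g_b]\quad\text{(forward)}.
\]
The first alternative does not depend on the occurrence. So if $k_a$ points forward once, it does so at every occurrence. By irredundancy there are two different continuations. The corresponding geodesics have bounded Gromov product at $1$, so a long $k_a$ cannot be close to both.

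Hence every long $k_a$ points backward. But then, for a continuation $(\gam,b)$ of $a$, the element $k_{b^{-1}}=\gam^{-1}k_a\gam$ is long and points forward for $b^{-1}$. This is a contradiction. All $k_a$ are therefore bounded, and so are the fibres.
\end{proof}

Assume from now on that $m<\infty$. Proposition~\ref{prop:lower} and \eqref{eq:rough} bound the ranks of irredundant templates of multiplicity $m$. Thus $0\leq d<\infty$, and the lower bound in Theorem~\ref{thm:main}(2) follows.

\subsection{The sharp upper bound}
The plan is to write each solution as a value of a template with shortest possible coefficients. We then show that these coefficients have growth exponent at most $\delta/(m+1)$.

Fix $R$, depending only on the action on $X$, with two properties. First, $\Gam$ is $R/2$-dense in $X$. Second, if the ends of a geodesic are within $C$ of another geodesic, then its points at distance more than $C+R$ from its ends are within $R/2$ of that geodesic.

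Let $y$ satisfy $\Phi$ in $\Gam$, and fix geodesics $[1,y_i]$. A \emph{presentation} of $y$ is an expression $y=w(g)$, where $w$ is an irredundant template of multiplicity $m$ and rank $r\geq0$, subject to the following condition. The successive breakpoints of the $i$-th entry lie within $R$ of points which occur in the same order on $[1,y_i]$.

Presentations exist, since we may take $r=0$ and $w=y$. Let $\gam$ denote the tuple of coefficients of $w$. As $r\leq d+1$, the condition on breakpoints gives
\begin{equation}\label{eq:efficient}
|\gam|+m|g|\leq|y|+O(1).
\end{equation}

The \emph{shape} $\tau$ of $w$ is the sequence of symbols in each entry, and we write $w=\tau(\gam)$. Only finitely many shapes occur. For each of them, $\Psi_\tau(\gam):=\Phi(\tau(\gam))$ is a special formula with constants in $\Gam_r$. Proposition~\ref{prop:dec} therefore gives a decomposition $\gam=v(z_1,\dots,z_s)$ with multiplicities $\mu_j$.

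\begin{lemma}\label{lem:minimal}
There is $C_1$, independent of $y$, such that in a presentation with $|\gam|$ minimal, $|z_j|>C_1$ implies $\mu_j\geq m+1$.
\end{lemma}
\begin{proof}
Let $v_j$ be obtained from $v$ by keeping only $T_j$, as in Proposition~\ref{prop:dec}(1). The tuple $\tau(v_j)$ is in normal form and satisfies $\Phi$ in $\Gam_r*\langle T_j\rangle$. By \eqref{eq:atleast} we have $\mu_j\geq m$.

Suppose $\mu_j=m$. Then $\tau(v_j)$ is a template of rank $r+1$ with value $y$ at $(g,z_j)$. By Proposition~\ref{prop:dec}(3) and (H2), its coefficients have total length at most $|\gam|-m|z_j|+O(1)$. Its new breakpoints are within a constant $C'$ of the geodesics $[1,y_i]$, and in the correct order up to an error $C'$. The constants are uniform, as there are finitely many shapes.

Choose $C_2$ large compared with $C'$ and $R$, and suppose $|z_j|$ is much larger than $C_2$. Write $z_j=uz'u'$, where $u$ and $uz'$ are within $R/2$ of the two points of $[1,z_j]$ at distance $C_2$ from its ends. Substitute $T_j\mapsto ut_{r+1}u'$. The new template has value $y$ at $(g,z')$. The old breakpoints are unchanged. The new ones are now within $R$ of the geodesics and in the correct order. The coefficients have total length at most
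\[
|\gam|-m|z_j|+2mC_2+O(1),
\]
which is less than $|\gam|$ if $|z_j|$ exceeds a suitable constant $C_1$.

If this template is redundant, merge letters as in Subsection~\ref{subsec:merge} until it is not. Each merge replaces $g_a$ by the value of the factor $a\gam b$, and only deletes coefficients and breakpoints. We reach a presentation of $y$ with shorter coefficients, contradicting minimality.
\end{proof}

By Lemma~\ref{lem:minimal} and Corollary~\ref{cor:count}, at most $(\ell+2)^{O(1)}e^{\delta\ell/(m+1)}$ templates with $\ell\leq|\gam|<\ell+1$ occur in minimal presentations. By \eqref{eq:efficient} and (H1), each of them presents $O(n^de^{\delta(n-\ell)/m})$ tuples of length at most $n$. Therefore
\[
N_\Phi(n)\leq O\bigl(n^de^{\delta n/m}\bigr)\sum_{\ell\geq0}(\ell+2)^{O(1)}e^{-\delta\ell/(m(m+1))}.
\]
The series converges, which completes the proof of Theorem~\ref{thm:main}(2).

\subsection{Computing the invariants}
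Let $\Phi$ be existential. Generate the hyperbolic group $\Gam_r$ by generators of $\Gam$ and the letters $t_i$. Its geodesic words form a regular language, and the symbols in a geodesic word are those of the normal form. So Theorem~\ref{thm:dec}(2) allows us to require that an unknown lies in $\Gam$, lies outside $\Gam$, or contains a prescribed number of symbols. We can thus decide whether $m$ is finite, and then find it.

For each $r$ there are finitely many shapes of multiplicity $m$. Being in normal form and being irredundant are Boolean combinations of equations between the coefficients. Hence we can decide whether an irredundant template of rank $r$ exists. By Lemma~\ref{lem:generic}(3), the ranks which occur form an initial segment of the positive integers. The first failure is at $r=d+2$. This proves Theorem~\ref{thm:main}(3).

\subsection{Proof of Theorem~\ref{thm:conj}}
Replace $\Phi$ by the special formula saying that a conjugate of $y$ satisfies $\Phi$. This changes neither $N_\Phi^\circ$ nor $m^\circ$.

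For the upper bound, take $y$ shortest in its conjugacy class. The Gromov product of $y$ and $y^{-1}$ at $1$ is bounded, since otherwise conjugation by an initial segment would shorten $y$. Decompose $y$ by Proposition~\ref{prop:dec} and keep a single letter $T_j$. This gives an element $\gam_0a_1\cdots a_{\mu_j}\gam_{\mu_j}$ satisfying $\Phi$.

If cyclic reduction removes a symbol, then $a_{\mu_j}=a_1^{-1}$ and $\gam_{\mu_j}\gam_0=1$. In that case the endpoint of the first occurrence of $z_j^{\pm1}$ is close to both $[1,y]$ and $[1,y^{-1}]$. It lies at distance at least $|z_j|-O(1)$ from $1$, so $|z_j|$ is bounded. Thus every sufficiently long $z_j$ has $\mu_j\geq m^\circ$, and Corollary~\ref{cor:count} gives the upper bound. This includes the case $m^\circ=\infty$.

For the lower bound, take a cyclically reduced $w=\gam_0a_1\cdots a_\mu\gam_\mu$ satisfying $\Phi$, with $\mu=m^\circ$. Run the proof of Proposition~\ref{prop:lower} with $(\gam_\mu\gam_0)^{\pm1}$ added to $\Omega$. We obtain at least $c\,e^{\delta n/m^\circ}$ elements $y$ of length at most $n$. For each of them, the broken path through all powers of $y$ is a uniform quasigeodesic by (H3). So $1$ is within $O(1)$ of an axis of $y$. If $h^{-1}yh$ is another of these elements, then $h$ is within $O(1)$ of that axis. This leaves $O(n)$ choices for $h$ modulo $\langle y\rangle$, and the lower bound follows.

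Finally, every cyclically reduced element involving $t_1$ is conjugate to one whose geodesic words begin with a symbol $a$ and do not end with $a^{-1}$. This is a regular condition, so $m^\circ$ is computed in the same way as $m$.

\section{Examples}\label{sec:ex}

\begin{example}
All pairs $(m,d)$ occur. The diagonal of $\Gam^m$ has growth of order $e^{\delta n/m}$, and the product of $d+1$ copies of it has growth of order $n^de^{\delta n/m}$.
\end{example}

\begin{example}
Let $\Phi(y)$ say that $y$ is a commutator. Exponent sums exclude multiplicity one, so $m=2$. The word
\[
t_5\,t_2t_3t_4\,t_2^{-1}t_1^{-1}t_3^{-1}t_4^{-1}\,t_1\,t_5^{-1}
\]
is conjugate to the commutator $abca^{-1}b^{-1}c^{-1}$, where $a=t_1t_2$, $b=t_3$ and $c=t_4$. No factor of length two is repeated in this word and its inverse, so it is an irredundant template. Hence $d\geq4$ for every $\Gam$. In a free group, every commutator is obtained from this word by a substitution without cancellation \cite{Wicks}. So the free group of rank $q\geq2$ has on the order of $n^4(2q-1)^{n/2}$ commutators of length at most $n$, in agreement with \cite{Park}.
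\end{example}

\begin{example}
The integrality of $d$ fails in free monoids. Over $q\geq2$ letters, consider the triples $(x,x,u)$ such that $x=vuv'$ for some $v,v'$. A word of length at most $n$ has at most $\min(q^j,n+1)$ factors of length $j$. Hence
\[
N(n)=O\Bigl(\sum_j q^{(n-j)/2}\min(q^j,n+1)\Bigr)=O\bigl(\sqrt n\,q^{n/2}\bigr).
\]
Conversely, let $j=\lfloor\log_qn\rfloor$ and choose $x$ uniformly among words of length $\lfloor(n-j)/2\rfloor$. Two distinct positions carry the same factor of length $j$ with probability $q^{-j}$, so the expected number of such coincidences is $O(n)$. By the Markov and Cauchy--Schwarz inequalities, at least half of the words $x$ have at least $cn$ distinct factors of length $j$. Thus $N(n)\asymp\sqrt n\,q^{n/2}$.
\end{example}

\end{document}
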